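# Thue inequalities: the Mueller–Schmidt conjecture and a uniform form of Mahler's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an irreducible integral binary form of degree $r\ge3$ with at most $s+1$ nonzero coefficients, and let $A_F$ be the area of the region $|F|\le1$. We prove that $|F(x,y)|\le h$ has $A_Fh^{2/r}+O(s\,h^{1/r})$ integer solutions, with an absolute implied constant. The error term is optimal for every $r$, $s$ and $h$. This proves the 1988 conjecture of Mueller and Schmidt that the number of solutions is $O(s\,h^{2/r})$. It also sharpens Mahler's asymptotic formula and makes it uniform in $F$.

## 1. Introduction

Throughout, $F(x,y)=\sum_{i=0}^r a_ix^iy^{r-i}\in\mathbb Z[x,y]$ is irreducible over $\mathbb Q$, has degree $r\ge3$, and has at most $s+1$ nonzero coefficients, where $1\le s\le r$. The choice $s=r$ covers every irreducible form. We write $D_F$ for the discriminant, $H_F=\max|a_i|$, and $A_F$ for the area of $\{|F|\le 1\}\subset\mathbb R^2$.

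For real $h\ge1$, let $N_F(h)$ be the number of integer solutions of
$$|F(x,y)|\le h,$$
and let $P_F(h)$ be the number with $\gcd(x,y)=1$. **Constants implied by $O$, $\ll$ and $\asymp$ are absolute** unless a subscript is shown.

Akhtari [A1] used the Thue–Siegel method to show that, for totally real quartic forms with vanishing $J$-invariant, $|F|=1$ has at most 12 solutions up to sign. She also bounded the number of large primitive solutions of $|F|\le h$. The general question behind such results goes back to Siegel and Mahler: what governs the number of solutions, uniformly in $F$? We answer it for Thue inequalities, up to an absolute constant.

### Previous results

**Upper bounds.** Bombieri and Schmidt [BS] proved $N_F(1)\ll r$. Siegel had suggested that bounds should depend on the number of coefficients. Schmidt [S] and Mueller and Schmidt [MS] proved, respectively,
$$N_F(h)\ll \sqrt{rs}\;h^{2/r}(1+\log h^{1/r}),\qquad N_F(h)\ll s^2h^{2/r}(1+\log h^{1/r}).$$
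Schmidt conjectured that the logarithm can be removed. Mueller and Schmidt conjectured in addition that $s^2$ can be replaced by $s$, giving
$$N_F(h)\ll s\,h^{2/r}.\tag{1}$$
The following partial results were known.

- Thunder [T1] proved $N_F(h)\ll_r h^{2/r}$.
- Saradha and Sharma [SS] reduced the factor $s^2$ under conditions on the exponents or the coefficients.
- Akhtari and Bengoechea [AB] proved $P_F(h)\ll s$ when $r\ge s^2$ and $h$ is small in terms of $D_F$.
- Bengoechea [Ben] proved (1) when $|D_F|>(r(r-1))^{8r(r-1)}$.

To my knowledge, (1) was open even for $h=1$.

**Asymptotics.** Mahler [M] proved
$$N_F(h)=A_Fh^{2/r}+O_F(h^{1/(r-1)}).$$
For odd $r$, Thunder [T2] obtained the error term $O_r(h^{2/(r+1)})$. The survey [EGS] records that an error term depending only on $r$ and $h$ had not been obtained for even $r$.

### New results

**Theorem 1.** *For all $F$ as above and all $h\ge1$,*
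$$\bigl|N_F(h)-A_Fh^{2/r}\bigr|\ll s\,h^{1/r}.$$

Bean proved that $A_F\le16$ (Theorem A below). Hence:

**Corollary 2.** *We have $N_F(h)\ll h^{2/r}+s\,h^{1/r}$. In particular, conjecture (1) holds, and $|F(x,y)|=1$ has $O(s)$ solutions.*

For primitive solutions we can say more.

**Theorem 3.** *Put $V=A_Fh^{2/r}$. Then*
$$P_F(h)\ll V+s+\frac{\log h}{r\log(2+1/V)}.$$
*In particular:*

*(a) $P_F(h)\ll h^{2/r}+s$.*

*(b) If $0<\varepsilon<1$ and $h\le|D_F|^{(1-\varepsilon)/(2(r-1))}$, then $P_F(h)\ll s+1/\varepsilon$.*

Bounds independent of $h$ were known for exponents of $|D_F|$ below $1/(4(r-1))$ (Győry [G], Akhtari [A2]), and for the exponent $2/(5(r-1))$ when $r\ge3s$ [Ben]. The threshold $1/(2(r-1))$ in (b) is best possible.

Mueller and Schmidt made a second conjecture, recorded in [AB, §1]: if $h\le H_F^{1-s/r-\rho}$, then $P_F(h)$ is bounded in terms of $s$ and $\rho$. We prove it for $r\ge2s$.

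**Theorem 4.** *If $r\ge2s$, $\rho>0$ and $h\le H_F^{1-s/r-\rho}$, then $P_F(h)\ll s+e^{16/\rho}$.*

Some restriction on $(r,s)$ is necessary, since §6 gives a counterexample for $(r,s)=(3,2)$. We do not decide the other cases with $s<r<2s$.

Section 6 also shows that Theorem 1, Corollary 2 and Theorem 3(a) are sharp. For every $r$, $s$ and $h$,
$$\sup_F|N_F(h)-A_Fh^{2/r}|\asymp s\,h^{1/r},\qquad \sup_FN_F(h)\asymp h^{2/r}+s\,h^{1/r},\qquad \sup_FP_F(h)\asymp h^{2/r}+s.\tag{2}$$
Our constants are effective but large, so they do not improve numerical bounds such as the 12 of [A1].

### Method and quoted results

The proof has three steps.

1. The roots of a sparse polynomial are well distributed in argument. This is a classical fact, associated with Biernacki, Hayman and Khovanskii. We deduce that, in a quadrant, cancellation in all but $s$ of the linear factors of $F$ costs at most $e^r$ *in total*. After taking $r$-th roots this loss is an absolute constant.
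2. We sum a gap principle over the remaining $s$ roots. This summation, and the minimal-height normalisation for dense forms, adapt ideas from [BS]. It follows that all but $O(s)$ primitive solutions have size bounded by a fixed power of $2h^{1/r}$.
3. We cut the plane into cones adapted to the continued fractions of these roots, as in Klein's geometric picture of continued fractions. We count lattice points in each cone in its own basis. Step 2 shows that the errors add up to $O(sh^{1/r})$.

We use two published theorems.

**Theorem A** (Bean [Bea]). $A_F\le16\,|D_F|^{-1/(r(r-1))}\le 16$.

**Theorem B** (Thue–Siegel principle; [BS, p. 74], restated in [SS, §4]). *Let $\alpha$ be algebraic of degree $r\ge3$ and Mahler measure $M_0$. For $0<a<b<1$ put*
$$\lambda=\frac{\sqrt{2(r+a^2)}}{1-b},\qquad \delta=\frac{2(b^2-a^2)}{(r-1)(r+a^2)},\qquad \Gamma=4\exp\Bigl(\frac{\log M_0+r/2}{a^2}\Bigr),$$
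*and suppose $\lambda<r$. Call a reduced fraction $x/y$ very good if*
$$|\alpha-x/y|<\bigl(\Gamma\max(|x|,|y|)\bigr)^{-\lambda}.$$
*If $x/y$ and $x'/y'$ are very good, then*
$$\log\bigl(\Gamma\max(|x'|,|y'|)\bigr)\le\delta^{-1}\log\bigl(\Gamma\max(|x|,|y|)\bigr).$$

We take $a=1/20$ and $b=1/10$. Then $\lambda\le0.91r$ and $\delta^{-1}\le67r^2$ for all $r\ge3$.

## 2. Normalisation and the roots of $F$

For a factorisation $F=\prod_j(p_jx+q_jy)$ over $\mathbb C$, put
$$M=M(F)=\prod_{j=1}^r(|p_j|^2+|q_j|^2)^{1/2}.$$
This does not depend on the factorisation. We have $M\ge|a_r|\ge1$ and $H_F\le2^{r/2}M$. We distinguish two cases.

- **Sparse case, $r\ge2s$.** Put $n=s$ and leave $F$ unchanged.
- **Dense case, $r<2s$.** Put $n=r$ and replace $F$ by a $GL_2(\mathbb Z)$-equivalent form with minimal $M$. This does not change $N_F$, $P_F$, $A_F$ or $D_F$. In this case the number of nonzero coefficients plays no further role.

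In both cases $n\le\min(r,2s)$. The forms $F(\pm x,\pm y)$ are normalised in the same way, so it suffices to work in the quadrant $Q=\{x,y\ge0\}$. Let $\mathcal P$ be the set of primitive integer vectors $v=(x,y)$ with $x,y\ge1$. We write $|v|$ for the Euclidean norm and $v^\perp=(-y,x)$.

Let $\alpha_1,\dots,\alpha_r$ be the roots of $F(z,1)$, ordered so that $\theta_j=|\arg\alpha_j|\in[0,\pi]$ is nondecreasing. For $n<j\le r$ put $\kappa_j=(j-n)/r$. Such indices occur only in the sparse case, and
$$\prod_{j>n}\kappa_j=\frac{(r-n)!}{r^{r-n}}\ge\frac{r!}{r^r}\ge e^{-r}.\tag{3}$$

**Lemma 5.** *For $j>n$ and $(x,y)\in Q$ we have $|x-\alpha_jy|\ge\kappa_j(x+|\alpha_j|y)$.*

*Proof.* Let $f(z)=F(z,1)$. Take $\theta\in(0,\pi)$ different from all the $\theta_j$ and with $\sin r\theta\ne0$. Then $\operatorname{Im}f(te^{i\theta})$ is a nonzero real polynomial in $t$. It has at most $s$ terms, because the constant term $a_0\neq0$ drops out. By Descartes' rule it has at most $s-1$ positive zeros.

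These zeros cut $(0,\infty)$ into at most $s$ intervals, on each of which $f(te^{i\theta})$ stays in a half-plane. So the net change of $\arg f$ along the ray $\arg z=\theta$ is at most $s\pi$ in absolute value. The same holds on the conjugate ray. On a large circular arc joining the two rays, the change is $2r\theta+o(1)$.

By the argument principle, at most $s+r\theta/\pi$ roots satisfy $|\arg\alpha|<\theta$. Letting $\theta$ decrease to $\theta_j$ gives $\theta_j\ge\pi\kappa_j$. This inequality is trivial if $\theta_j=\pi$. Finally,
$$|x-\alpha_jy|^2=(x-|\alpha_j|y)^2+4x|\alpha_j|y\sin^2\tfrac{\theta_j}2\ge(x+|\alpha_j|y)^2\sin^2\tfrac{\theta_j}2,$$
and $\sin(\theta_j/2)\ge\theta_j/\pi$. ∎

Put
$$m=M^{1/r},\qquad \ell=\log(2m),\qquad L_j(v)=\frac{x-\alpha_jy}{\sqrt{1+|\alpha_j|^2}},\qquad \Lambda_j(v)=\frac{x+|\alpha_j|y}{\sqrt{1+|\alpha_j|^2}}.$$
From now on $(p_j,q_j)$ is the coefficient vector of $L_j$. It has norm 1, so $|L_j(v)|\le|v|$. On $Q$ we have $\Lambda_j(v)\ge\min(x,y)$. Hence Lemma 5 gives
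$$|L_j(v)|\ge\kappa_j\Lambda_j(v)\ge\kappa_j\ge1/r\qquad(v\in\mathcal P,\ j>n).\tag{4}$$

We work with
$$G(v)=|F(v)|^{1/r}=m\prod_j|L_j(v)|^{1/r}.$$
This function is homogeneous of degree one, and $G\ge1$ at nonzero integer vectors. For $v\in\mathcal P$ define
$$\mu_j(v)=\max\Bigl(|L_j(v)|,\frac1{2|v|}\Bigr),\qquad G^*(v)=m\prod_j\mu_j(v)^{1/r},\qquad E_j(v)=\log\frac{\mu_j(v)}{|L_j(v)|}\ge0.$$
By (4), $E_j(v)\le\log(1/\kappa_j)$ for $j>n$. So (3) gives
$$\sum_{j\le n}E_j(v)\ge r\Bigl(\log\frac{G^*(v)}{G(v)}-1\Bigr).\tag{5}$$

## 3. Only $O(s)$ primitive solutions are large

**Lemma 6.** *Let $v,w\in\mathcal P$ be distinct, with $|v|\le|w|$, $E_j(v)>0$ and $E_j(w)>0$. Then $\log|w|\ge\log|v|+E_j(v)$.*

*Proof.* We have $L_j(v)w-L_j(w)v=\det(v,w)\,(-q_j,p_j)$. Therefore
$$1\le|L_j(v)||w|+|L_j(w)||v|\le|L_j(v)||w|+\tfrac12.$$
Thus $|w|\ge1/(2|L_j(v)|)=|v|e^{E_j(v)}$. ∎

**Lemma 7.** *Let $\tau>0$ and $Y\ge1$. The number of $v\in\mathcal P$ with $|v|\le Y$ and $G^*(v)\ge e^{1+\tau}G(v)$ is at most*
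$$n+\frac{n\log Y}{r\tau}.$$

*Proof.* Let $\Sigma$ be the set of these vectors. For each $j\le n$, list the elements of $\Sigma$ with $E_j>0$ in order of nondecreasing norm, and mark the last one. At most $n$ elements are marked. Let $\Sigma'$ be the set of unmarked elements.

By Lemma 6 and telescoping, $\sum_{v\in\Sigma'}E_j(v)\le\log Y$ for each $j\le n$. Summing over $j$ and using (5) gives $r\tau\,\#\Sigma'\le n\log Y$. ∎

To apply Lemma 7 we need lower bounds for $G^*$.

**Lemma 8.** *Let $v\in\mathcal P$.*

*(i) In the sparse case $G^*(v)\ge e^{-2}m^{1-s/r}$. In the dense case $G^*(v)\ge e^{-1}m$.*

*(ii) Let $\nu_1\ge\dots\ge\nu_r\ge0$ be the numbers $\log(|v|/|L_j(v)|)$ arranged in decreasing order. Then $\sum_j(j-1)\nu_j\le r^2\ell$.*

*(iii) $\log G^*(v)\ge\frac1{42}(\log|v|+\ell)-3$.*

*Proof.* (i) Consider first the sparse case. We have $\Lambda_j(v)=|p_j|x+|q_j|y$. The two summands differ by at most $|L_j(v)|$, and the smaller one is at most $\min(x,y)$. Since $2|v|\mu_j(v)\ge1$,
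$$\Lambda_j(v)\le|L_j(v)|+2\min(x,y)\le\bigl(1+4|v|\min(x,y)\bigr)\mu_j(v)\le7xy\,\mu_j(v).$$
Use this for $j\le s$, and use (3) and (4) for $j>s$. We get
$$G^*(v)^r\ge e^{-r}(7xy)^{-s}\,T,\qquad\text{where } T=M\prod_j\Lambda_j(v)=|a_r|\prod_j(x+|\alpha_j|y).$$
Now $T\ge\max(|a_r|x^r,|a_0|y^r)\ge\max(x,y)^r$, and also $T\ge M\min(x,y)^r$. Since $r-s\ge s$,
$$T=T^{s/r}T^{1-s/r}\ge M^{1-s/r}\max(x,y)^s\min(x,y)^{r-s}\ge M^{1-s/r}(xy)^s.$$
The claim follows because $7^s\le7^{r/2}\le e^r$.

In the dense case, complete $v$ to a basis of $\mathbb Z^2$ by a vector $w=tv+v^\perp/|v|^2$ with $|t|\le\frac12$. Then
$$|L_j(w)|\le\tfrac12|L_j(v)|+1/|v|\le\tfrac52\mu_j(v).$$
The form $F(Xv+Yw)$ is equivalent to $F$. By minimality of $M$, and since $1+25/4<e^2$,
$$M\le M\prod_j\bigl(|L_j(v)|^2+|L_j(w)|^2\bigr)^{1/2}\le e^rG^*(v)^r.$$

(ii) The identity $(p_iq_j-p_jq_i)v=L_i(v)(q_j,-p_j)-L_j(v)(q_i,-p_i)$ gives
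$$|p_iq_j-p_jq_i|\le2\max(|L_i(v)|,|L_j(v)|)/|v|.$$
Hence
$$1\le|D_F|^{1/2}=M^{r-1}\prod_{i<j}|p_iq_j-p_jq_i|\le M^{r-1}2^{r(r-1)/2}\exp\Bigl(-\sum_j(j-1)\nu_j\Bigr).$$
Taking logarithms proves (ii).

(iii) By definition,
$$\log G^*(v)=\log m+\log|v|-\frac1r\sum_j\min\bigl(\nu_j,\log(2|v|^2)\bigr).$$
Let $k=\lfloor r/3\rfloor$, so that $k\ge r/5$. The terms with $j\le k$ add up to at most $\frac r3\log(2|v|^2)$. By (ii), the other terms add up to at most $r^2\ell/k\le5r\ell$. Therefore
$$\log G^*(v)\ge\tfrac13\log|v|-6\ell.$$
By (i), in both cases we also have $\log G^*(v)\ge\frac12\ell-3$. Adding 13 times the second inequality to the first gives
$$14\log G^*(v)\ge\tfrac13\log|v|+\tfrac12\ell-39,$$
which implies (iii). ∎

The next result is the arithmetic core of the paper. Its size threshold depends neither on the degree nor on the coefficients.

**Proposition 9.** *For every $X\ge1$, there are $O(n)$ vectors $v\in\mathcal P$ with $G(v)\le X$ and $|v|\ge(e^4X)^{84}$.*

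*Proof.* Put
$$\tau=(\ell+\log X)/84,\qquad Y=\exp\bigl(10^4r(\ell+\log X)\bigr).$$
For the vectors in question, Lemma 8(iii) gives
$$\log\frac{G^*(v)}{G(v)}-1\ge\frac{\log|v|+\ell}{42}-4-\log X\ge\frac{\log|v|+\ell}{84}\ge\tau.$$
By Lemma 7, only $O(n)$ of them have $|v|\le Y$.

Now suppose $|v|>Y$. We have $\sum_j\nu_j=r\log(m|v|/G(v))$, and $\sum_{j\ge2}\nu_j\le r^2\ell$ by Lemma 8(ii). So
$$\nu_1\ge r\log|v|-r\log X-r^2\ell\ge0.95\,r\log|v|.$$
Thus, for some $j$,
$$|L_j(v)|\le|v|^{1-0.95r}.\tag{6}$$
The right side is less than $1/r$, so $j\le n$ by (4). It remains to show that, for fixed $j$, only $O(1)$ vectors $v\in\mathcal P$ with $|v|>Y$ satisfy (6).

Since $\sqrt{1+|\alpha_j|^2}\le M$, we have $|x-\alpha_jy|\le M|L_j(v)|\le M$. Hence $x\le2My$ and $|v|\le3My$. Therefore
$$|\alpha_j-x/y|\le3M^2|v|^{-0.95r}.$$
Apply Theorem B to $\alpha_j$. As $M_0\le M$, we have $\log\Gamma\le401r\ell$. Also $\log(3M^2)\le2r\ell$. So
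$$\log(3M^2)+\lambda\log\Gamma\le366r^2\ell<0.04\,r\log|v|\le(0.95r-\lambda)\log|v|.$$
This shows that $x/y$ is very good. By Theorem B, any two such vectors $v,w$ satisfy
$$\log|w|\le67r^2(\log\Gamma+\log|v|)\le134r^2\log|v|.$$

On the other hand, (6) gives $E_j(v)\ge(0.95r-2)\log|v|-\log2>0$. By Lemma 6, two distinct such vectors with $|v|\le|w|$ satisfy
$$\log|w|\ge(0.95r-1)\log|v|-\log2\ge\tfrac r2\log|v|.$$
If there are $k$ such vectors, then $(r/2)^{k-1}\le134r^2$. Since $r\ge3$, this forces $k=O(1)$. ∎

## 4. Proof of Theorem 1

Put $B=h^{1/r}$ and $S=\{v\in Q:G(v)\le B\}$.

### 4.1. A piecewise concave model for $G$

Define functions $g_j$ on $Q$ as follows.

- If $j>n$ or $\operatorname{Re}\alpha_j\le0$, put $g_j(x,y)=x+|\alpha_j|y$.
- Otherwise choose a positive irrational $\beta_j$ with $|\beta_j-\operatorname{Re}\alpha_j|\le|\operatorname{Im}\alpha_j|$, and put
$$g_j(x,y)=|x-\beta_jy|+|\alpha_j-\beta_j|y.$$
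If $\alpha_j$ is real, this means $\beta_j=\alpha_j$, which is irrational because $F$ is irreducible.

Call the rays $\{(\beta_jy,y):y>0\}$ *special*. There are at most $n$ of them, and they contain no lattice points. On a convex cone in $Q$ that avoids the special rays, each $g_j$ is linear and is positive away from the origin.

Put $\kappa_j=1/4$ for $j\le n$. Then, for every $j$ and all $(x,y)\in Q$,
$$\kappa_j\,g_j(x,y)\le|x-\alpha_jy|\le g_j(x,y).\tag{7}$$
The upper bound is the triangle inequality. For $j>n$ the lower bound is Lemma 5. If $j\le n$ and $\operatorname{Re}\alpha_j\le0$, then $|x-\alpha_jy|^2\ge x^2+|\alpha_j|^2y^2\ge g_j^2/2$. In the remaining case,
$$|\alpha_j-\beta_j|y\le\sqrt2\,|\operatorname{Im}\alpha_j|\,y\le\sqrt2\,|x-\alpha_jy|,$$
so $g_j\le(1+2\sqrt2)|x-\alpha_jy|$. This proves (7). By (3),
$$\frac1r\sum_{j=1}^r\log\frac1{\kappa_j}\le\log(4e).\tag{8}$$

### 4.2. Counting in one cone

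Call a triple $(w,u,w')$ of integer vectors in $Q$ *admissible* if $(w,u)$ is a basis of $\mathbb Z^2$ and $w'=w+cu$ for an integer $c\ge1$. Its *cone* is
$$\langle w,w'\rangle=\mathbb R_{\ge0}w+\mathbb R_{\ge0}w'.$$
The ray through $w+w'$ divides the cone into two closed *halves*.

**Lemma 10.** *Let $(w,u,w')$ be admissible, and suppose its cone avoids the special rays. Let $\Omega$ be the intersection of $S$ with one half of the cone. Then the number of nonzero lattice points in $\Omega$, with or without those on its boundary, is*
$$\operatorname{area}(\Omega)+O\Bigl(\frac B{G(w)}+\frac B{G(u)}+\frac B{G(w')}\Bigr).$$

*Proof.* We treat the half containing $w$. For the other half, use the basis $(w',-u)$ in place of $(w,u)$.

For $0\le t\le c$ put $z(t)=w+tu$, and write
$$G(z(t))=\varphi(t)g(t),\qquad g(t)=|a_r|^{1/r}\prod_jg_j(z(t))^{1/r}.$$
Here $\varphi=\prod_j\varphi_j^{1/r}$, where $\varphi_j(t)$ is the value of $|x-\alpha_jy|/g_j(x,y)$ at $z(t)$.

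By (7), $\kappa_j\le\varphi_j\le1$. Each $\varphi_j^2$ is a quotient of polynomials of degree at most 2, so it has at most three intervals of monotonicity. The total variation of $\log\varphi_j$ is therefore at most $3\log(1/\kappa_j)$. By (8), the function $1/\varphi$ has supremum and total variation $O(1)$.

The function $g$ is a geometric mean of positive affine functions, so it is positive and concave on $[0,c]$. This has two consequences on $[0,c/2]$.

First, $g(t)\ge g(0)/2\ge G(w)/2$, and $1/g$ has at most two intervals of monotonicity. So $1/g$ has supremum and total variation $O(1/G(w))$.

Second, $t/g(t)$ is increasing. Write $u=(u_x,u_y)$. By linearity, (7) and the triangle inequality,
$$g_j(z(c/2))=\tfrac12\bigl(g_j(w)+g_j(w')\bigr)\ge\tfrac c2\,|u_x-\alpha_ju_y|.$$
Hence $g(c/2)\ge\frac c2G(u)$. So $t/g(t)$ has supremum and total variation at most $1/G(u)$.

Now take coordinates with respect to the basis $(w,u)$. This preserves the lattice and areas. The region $\Omega$ is bounded by two segments from the origin and by the arc
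$$t\longmapsto\frac B{\varphi(t)}\Bigl(\frac1{g(t)},\frac t{g(t)}\Bigr),\qquad0\le t\le c/2.$$
The estimates above show that its perimeter $L$ satisfies $L\ll B/G(w)+B/G(u)$.

If $L\ge1$, only $O(L)$ of the unit squares centred at lattice points meet the boundary. So the count is $\operatorname{area}(\Omega)+O(L)$. If $L<1$, then $\Omega$ lies in the disc of radius $L/2$ about the origin. It then contains no nonzero lattice point, and its area is at most $L$. The lemma follows in both cases. ∎

### 4.3. Dissecting the quadrant

**Lemma 11.** *There are a countable family $\mathcal T$ of admissible triples and a set $\mathcal U\subset\mathcal P$ with the following properties.*

*(a) The cones of the triples have disjoint interiors, and their union is $Q$ with the special rays removed.*

*(b) Apart from at most $4n+2$ exceptional triples, every triple has all three members in $\mathcal U$. Each element of $\mathcal U$ occurs in at most three non-exceptional triples.*

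*(c) For $R\ge1$, we have $\#\{u\in\mathcal U:|u|\le R\}\ll n\log(2R)$.*

*Proof.* Start with $\mathcal U=\emptyset$ and the two exceptional triples
$$((1,0),(0,1),(1,1)),\qquad((0,1),(1,0),(1,1)).$$
We remove the distinct special rays one at a time.

The next ray has irrational slope, so it lies in the interior of the cone of a current triple $(w,u,w+cu)$. More precisely, it lies in the interior of $\langle w+iu,\,w+(i+1)u\rangle$ for some integer $0\le i<c$. Delete that triple, and add the exceptional triples
$$(w,\,u,\,w+iu)\quad\text{if }i>0,\qquad (w+(i+1)u,\,u,\,w+cu)\quad\text{if }i+1<c.$$

The vectors $w+iu$ and $w+(i+1)u$ form a basis of $\mathbb Z^2$. Name them $u_0,u_1$ in such an order that the ray is spanned by $u_0+\gamma u_1$ with $\gamma>1$. The number $\gamma$ is irrational. Let $\gamma=[c_1;c_2,c_3,\dots]$ be its continued fraction, and put
$$u_{k+1}=u_{k-1}+c_ku_k\qquad(k\ge1).$$
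By the standard properties of convergents, consecutive $u_k$ form bases of $\mathbb Z^2$. The directions of the even and the odd $u_k$ converge monotonically to the ray from opposite sides. So the triples $(u_{k-1},u_k,u_{k+1})$, $k\ge1$, are admissible, and their cones dissect $\langle u_0,u_1\rangle$ with the ray removed.

Add these triples, declaring those with $k=1,2$ exceptional. Add the vectors $u_k$, $k\ge2$, to $\mathcal U$.

After at most $n$ steps, (a) holds. Each step creates at most four exceptional triples. The vectors added to $\mathcal U$ at a given step are distinct and lie in the interior of a previous cone. All earlier elements of $\mathcal U$ lie on boundary rays of previous cones. So no vector is added twice, and (b) follows.

Finally, the coordinate sums of each sequence $(u_k)$ grow at least as fast as the Fibonacci numbers. This gives (c). ∎

### 4.4. Summing the errors

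Let $k\ge1$. By Proposition 9 with $X=2^k$ and by Lemma 11(c),
$$\#\{u\in\mathcal U:G(u)\le2^k\}\ll n+n\log\bigl(2(e^42^k)^{84}\bigr)\ll nk.$$
Since $G\ge1$ on $\mathcal U$, it follows that
$$\sum_{u\in\mathcal U}\frac1{G(u)}\ll\sum_{k\ge1}\frac{nk}{2^k}\ll n.$$
Using Lemma 11(b), and $G\ge1$ for the members of exceptional triples, we obtain
$$\sum_{(w,u,w')\in\mathcal T}\Bigl(\frac1{G(w)}+\frac1{G(u)}+\frac1{G(w')}\Bigr)\ll n.\tag{9}$$

Assign each nonzero lattice point of $S$ to one half-cone containing it. The number assigned to a given half-cone lies between the two counts in Lemma 10. The special rays have area zero. So summing Lemma 10 over all half-cones and using (9) gives
$$\#\bigl(S\cap\mathbb Z^2\setminus\{0\}\bigr)=\operatorname{area}(S)+O(nB).$$
Now add the four quadrants. The coordinate axes contain at most $4B+1$ solutions, and $n\le2s$. Hence
$$N_F(h)=A_FB^2+O(sB).$$
This proves Theorem 1, and with Theorem A it proves Corollary 2. ∎

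## 5. Primitive solutions

We keep the notation $B=h^{1/r}$. The axes contain only four primitive vectors, so it suffices to count the $v\in\mathcal P$ with $G(v)\le B$.

**Lemma 12.** *For $X>0$, at most $18A_FX^2$ vectors $v\in\mathcal P$ satisfy $G^*(v)\le X$.*

*Proof.* To each such $v$ attach the rectangle
$$R_v=\{\,tv+t'v^\perp/|v|^2:\ 1\le t\le2,\ |t'|\le\tfrac14\,\},$$
which has area $\frac12$. For $z\in R_v$ we have
$$|L_j(z)|\le2|L_j(v)|+\frac1{4|v|}\le3\mu_j(v).$$
So $R_v$ lies in $\{G\le3X\}$, which has area $9A_FX^2$.

It remains to show that the rectangles are disjoint. Suppose $z\in R_v\cap R_w$ with $v\ne w$. Then $|\det(v,z)|$ and $|\det(z,w)|$ are at most $\frac14$, and $|z|\ge\max(|v|,|w|)$. The identity
$$\det(v,w)\,z=\det(z,w)\,v+\det(v,z)\,w$$
now gives $|z|\le\frac14(|v|+|w|)\le\frac12|z|$, which is impossible. ∎

**Proof of Theorem 3.** Put $\tau=\frac12\log(2+1/V)$. Split the solutions into three classes.

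- Those with $|v|\ge(e^4B)^{84}$ number $O(n)$, by Proposition 9.
- Those with $G^*(v)\le e^{1+\tau}B$ number at most $18e^2(2V+1)$, by Lemma 12.
- The rest satisfy $|v|<(e^4B)^{84}$ and $G^*(v)>e^{1+\tau}G(v)$. By Lemma 7 and $n\le r$, they number at most $n+84(4+\log B)/\tau$.

Since $\tau\ge\frac12\log2$, this proves the main bound. Part (a) follows from $V\le16B^2$.

Under the hypothesis of (b), $|D_F|^{1/(r(r-1))}\ge B^{2+2\varepsilon}$. Theorem A then gives $V\le16B^{-2\varepsilon}$. So $V\le16$ and $\log(2+1/V)\gg\varepsilon\log B$, and (b) follows. ∎

**Proof of Theorem 4.** If $\rho\log B<8$, then $B^2<e^{16/\rho}$, and Theorem 3(a) gives the result.

Suppose $\rho\log B\ge8$. We are in the sparse case, so $F$ has not been changed. Put $\eta=H_F^{1/r}$. Then $1\le\eta\le\sqrt2\,m$ and $B\le\eta^{1-s/r-\rho}\le\eta$. By Lemma 8(i), every $v\in\mathcal P$ satisfies
$$G^*(v)\ge e^{-3}\eta^{1-s/r}\ge e^{-3}B^{1+\rho}\ge e^{1+\tau}B,\qquad\text{where }\tau=\tfrac12\rho\log B\ge4.$$
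Proposition 9 and Lemma 7 now bound the number of solutions by
$$O(n)+84(4+\log B)/\tau\ll s+1/\rho.$$
Since $1/\rho\le e^{16/\rho}$, the theorem follows. ∎

## 6. Sharpness

**Proof of (2).** The upper bounds have been proved. For the lower bounds, let $p$ be a prime and put
$$F_p(x,y)=y^r+p\,x^{r-s+1}\prod_{i=1}^{s-1}(x-iy).$$
This form has at most $s+1$ terms. It is irreducible, by Eisenstein's criterion applied to $F_p(1,y)$.

We have $F_p(i,1)=1$ for $0\le i\le s-1$. These vectors and their integer multiples give
$$P_{F_p}(h)\ge2s,\qquad N_{F_p}(h)\ge2s\lfloor h^{1/r}\rfloor\ge s\,h^{1/r}.$$
Since $F_p\equiv y^r\pmod p$, the prime $p$ divides the nonzero integer $D_{F_p}$. So $A_{F_p}\to0$ as $p\to\infty$, by Theorem A. This gives the first lower bound in (2), and the terms involving $s$ in the other two.

For $F=x^r+2y^r$, the vector $(1,0)$ and all vectors with $|x|,|y|\le h^{1/r}/2$ are solutions. Hence $N_F(h)\ge P_F(h)\gg h^{2/r}$. This completes the proof of (2). ∎

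**The exponent in Theorem 3(b).** Fix a form $F_0$ and $\varepsilon>0$, and let $F=kF_0$. Then $h=|D_F|^{(1+\varepsilon)/(2(r-1))}\ge k^{1+\varepsilon}$. So $P_F(h)\ge P_{F_0}(k^\varepsilon)$, which tends to infinity with $k$.

**Theorem 4 fails for $(r,s)=(3,2)$.** For positive integers $k\equiv1\pmod5$, let
$$F(x,y)=(k^4+3k^2+3)x^3-3(k^2+1)xy^2+2ky^3.$$
A substitution of determinant 1 gives
$$F\bigl(X+kY,\ kX+(k^2+1)Y\bigr)=3X^3+3kX^2Y-3XY^2-kY^3.$$
The right side has no linear factor modulo 5, so $F$ is irreducible.

Let $0<\rho<1/12$ and $h=H_F^{1/3-\rho}$. Since $H_F\ge k^4$, we have $h/k\to\infty$. The right side has coefficients $O(k)$, so each fixed primitive pair $(X,Y)$ gives a solution once $k$ is large. Hence $P_F(h)\to\infty$.
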